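\documentclass[11pt]{article}
\usepackage[english]{babel}
\usepackage{fullpage,enumerate,amsmath,amssymb,amsthm,hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbb S}
\newcommand{\E}{\mathcal E}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Rc}{\mathcal R}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Mc}{\mathcal M}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Bc}{\mathcal B}
\newcommand{\Zc}{\mathcal Z}
\newcommand{\Qc}{\mathcal Q}
\newcommand{\El}{E^{\rm loc}}
\newcommand{\Ed}{E^{\rm dip}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\dist}{dist}
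\DeclareMathOperator{\sgn}{sign}
\DeclareMathOperator{\dv}{div}

\title{Striped ground states for the three-dimensional micromagnetic energy of thin films with perpendicular anisotropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the full three-dimensional micromagnetic energy of a ferromagnetic film with perpendicular easy axis, quality factor $Q>1$ and no applied field. Exchange and anisotropy compete with the long-range stray field. Although the energy is invariant under rotations of the film plane, its ground states have long been expected to be periodic stripe domains.

We prove this for every sufficiently small thickness. The energy density of periodic stripes separated by Bloch walls is a lower bound on every flat torus, and no other magnetization attains it. We also determine the asymptotics of the period and of the ground state energy, including the prefactors.
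\end{abstract}

\section{Introduction}

The object of this paper is the micromagnetic energy of a film with perpendicular easy axis. Let $T$ be a flat two-dimensional torus, $t>0$, $I=(-t/2,t/2)$ and $\Omega=T\times I$. For $m\in H^1(\Omega;\Sp^2)$ set
\begin{equation}\label{eq:E}
\E(m)=\frac1t\Big(\int_\Omega|\nabla m|^2+Q(1-m_3^2)+\int_{T\times\R}|\nabla\varphi_m|^2\Big),\qquad \Delta\varphi_m=\dv(m1_\Omega)\ \text{ in }T\times\R .
\end{equation}
The three terms are the exchange, anisotropy and stray field energies. Lengths are measured in units of the exchange length. The quality factor $Q>1$ is fixed, and we write $q=\sqrt{Q-1}$.

The uniform states $m=\pm e_3$ have energy $|T|$. A wall between an up domain and a down domain costs about $4q$ per unit length, but lowers the stray field energy by an amount which grows logarithmically with the size of the domains. Since the works of Landau and Lifshitz \cite{LL} and Kittel \cite{Ki}, this competition has been analysed by assuming a pattern and optimizing its parameters. For thin films the expected pattern consists of straight, equally spaced stripes, whose width is exponentially large in $1/t$ \cite{KG,KP}. (In thick samples the domains branch instead \cite{CKO}.) The difficulty in proving this is the breaking of symmetry: nothing in \eqref{eq:E} selects a direction in the plane.

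Exact stripe formation has been established in simplified models, in which a perimeter competes with a repulsive kernel decaying like $|x|^{-p}$ in dimension $d$. Thin films correspond to $d=2$ and $p=d+1$. Giuliani and Seiringer \cite{GS} treated lattice systems with $p>2d$. For the continuum model built on the $1$-norm, introduced by Goldman and Runa \cite{GR}, Daneri and Runa \cite{DR} reached $p\ge d+2$; see \cite{DKR} for diffuse interfaces. Kerschbaum \cite{Ke} lowered the exponent slightly below $d+2$, and pointed to the characterization of minimizers for thin magnetic films as an open problem. That paper is our starting point. Among rotation invariant models, stripes are known to be optimal for $p\geq d+3$ near the critical coupling \cite{DR2}. Very recently Reggiani \cite{Re} proved their optimality for the Coulomb and Yukawa kernels in dimensions $2\le d\le7$, by a Fourier comparison method. All these results concern a scalar order parameter, and the rotation invariant ones concern sharp interfaces.

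For the energy \eqref{eq:E} itself, the closest result is due to Kn\"upfer, Muratov and Nolte \cite{KMN}. They proved that on large tori $1-\min\E/|T|$ is comparable to $tq\,e^{-2\pi q/t}$, and determined the total wall length up to constant factors. Bernand-Mantel, Slastikov and Muratov \cite{BSM} computed the optimal period within the class of stripes, in a reduced two-dimensional model. They record the global minimality of stripes as an unsolved conjecture.

Our aim is to prove the stripe conjecture for \eqref{eq:E}, with no reduction of the model. Given a map $(M_\nu,M_\tau,M_3):\R\times I\to\Sp^2$, we call \emph{stripes} with this profile the fields
\begin{equation}\label{eq:stripes}
m(x,z)=M_\nu(s,z)\,\nu\pm M_\tau(s,z)\,\nu^\perp+M_3(s,z)\,e_3,\qquad s=x\cdot\nu-s_0,
\end{equation}
where $\nu$ is a unit vector of the plane and $s_0\in\R$.

\begin{theorem}\label{thm:main}
Let $Q>1$. There is $\bar t>0$ such that for every $0<t\le\bar t$ there exist numbers $e^*<1$, $h^*>0$ and a $C^1$ profile $(M_\nu,M_\tau,M_3)$, periodic in $s$ with period $2h^*$, with the following properties.
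\begin{enumerate}[(i)]
\item For every flat torus $T$ and every $m\in H^1(T\times I;\Sp^2)$ one has $\E(m)\ge e^*|T|$.
\item Equality holds if and only if $m$ has the form \eqref{eq:stripes}. In particular, if $T=\R^2/L\Z^2$ with $L=2kh^*$, $k\in\mathbb N$, the minimizers of $\E$ are exactly the stripes \eqref{eq:stripes} which are $L\Z^2$-periodic.
\item Translation by $h^*$ changes the sign of $M_\nu$ and $M_3$ and preserves $M_\tau>0$. As $t\to0$, the difference between the profile and the Bloch wall $(0,\sech qs,\tanh qs)$ tends to zero uniformly on $|s|\le h^*/2$, and
\[
2h^*=(1+o(1))\frac{\pi^2e^{-\gamma_E}}{q}\,e^{2\pi q/t},\qquad e^*=1-(1+o(1))\frac{2t}{\pi h^*},
\]
where $\gamma_E$ is Euler's constant.
\end{enumerate}
\end{theorem}

The threshold $\bar t$ does not depend on $T$. It comes from a compactness argument and is not explicit. Stretching the stripes slightly shows that $\min\E/L^2\to e^*$ as $L\to\infty$ through all real values, so $e^*$ is the ground state energy in the thermodynamic limit. The period in (iii) is the one predicted in \cite{BSM}.

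The proof uses neither reflection positivity nor a Fourier comparison kernel. It has four ingredients.

First, we add to $m$ a fourth component which generates no stray field. This can only lower the minimum and does not change the energy of stripes. It removes Bloch lines and the choice of chirality from the problem. Minimizers of the relaxed problem are regular uniformly in $t$, and near \emph{every} point they are close to a constant or to a straight wall.

Second, we use the dual formulation of the stray field energy \cite{Br}. As trial potential we take the potential of the optimal stripes, composed with the signed distance from the walls. This is in the spirit of the method of interior parallels of Makai and P\'olya (see \cite{Po,He}). A conservation law for the stripes turns the resulting bound into an integral of twice the wall length minus the length of the parallel curves. By an inequality of Sz.-Nagy \cite{Sz}, this difference is nonnegative unless some wall is a short closed curve.

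Third, around short closed curves we improve the trial potential, and show that they cost a definite amount of energy.

Fourth, we take as walls not the zero set of $m_3$, but the curves obtained from it by one implicit step of curvature flow, in the manner of \cite{ATW}. This makes the remaining quadratic form coercive even in the direction of wall translations. All errors are then controlled by quantities which vanish on stripes, and this is why the conclusion is exact.

\section{Notation and preliminary results}

Points of the film are denoted by $(x,z)\in T\times I$, and functions on $T$ are identified with their periodic lifts. We write $\nabla'$ and $\Delta'$ for the horizontal gradient and Laplacian, $|D|=(-\Delta')^{1/2}$, and
\[
\av f=\frac1t\int_If\dd z,\qquad [f]_x=\Big(\int_{B_1(x)}\av{|f|^2}\Big)^{1/2}.
\]
The thickness $t$ is always small. The constants $c,C>0$ and those implicit in $\lesssim$, $\asymp$ and $O(\cdot)$ depend only on $Q$. The symbol $o(1)$ refers to $t\to0$ and is uniform in $T$ and in the minimizer under consideration. It may depend on the parameters $\lambda,A,R$ introduced in Section \ref{sec:rig}.

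From now on $m$ takes values in $\Sp^3\subset\R^4$. The energy is still \eqref{eq:E}, with $\varphi_m$ generated by $(m_1,m_2,m_3)$, and we identify $\R^3$ with $\{m_4=0\}$. Minimizers exist by the direct method. For $w\in\R^4$ we put
\[
w'=(w_1,w_2),\qquad w_n=(w_3,w_4),\qquad w_\perp=w-w_3e_3 .
\]
We call $m$ \emph{symmetric} if $m'$ is odd and $m_n$ is even in $z$. In that case we choose $\varphi_m$ odd in $z$.

\begin{definition}
A map $m\in H^1(\Omega;\Sp^3)$ is an \emph{equilibrium} if it is a weak solution, with Neumann boundary conditions, of
\begin{equation}\label{eq:EL}
-\Delta m+Qm_\perp+\nabla\varphi_m=\Lambda m,\qquad \Lambda=|\nabla m|^2+Q|m_\perp|^2+m\cdot\nabla\varphi_m,
\end{equation}
and if
\begin{equation}\label{eq:S}
\int\Lambda\xi^2\le\int|\nabla\xi|^2+Q\xi^2\qquad\text{for all }\xi\in H^1\cap L^\infty(\Omega).
\end{equation}
\end{definition}

Replacing $\xi^2$ by its periodization, one sees that \eqref{eq:S} also holds for compactly supported $\xi$ on $\R^2\times\bar I$.

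\begin{lemma}\label{lem:equil}
Every minimizer of $\E$ in $H^1(\Omega;\Sp^3)$ is an equilibrium.
\end{lemma}

\begin{proof}
Equation \eqref{eq:EL} is the Euler--Lagrange equation. The map $(\sqrt{1-\eps^2\xi^2}\,m,\eps\xi)$ takes values in $\Sp^4$. Replacing its last two components by their Euclidean norm does not increase the energy and gives a competitor for $m$. By \eqref{eq:EL}, the energy of this $\Sp^4$-valued map is $\E(m)+\eps^2t^{-1}\int(|\nabla\xi|^2+(Q-\Lambda)\xi^2)+o(\eps^2)$.
\end{proof}

For a field $f$ on $\Omega$, the stray field $\nabla\varphi_f$ is the $L^2$-orthogonal projection of $f1_\Omega$ onto gradients. Off the diagonal, this projection acts on the lift of $f$ through the dipole kernel, which is of size $|x-x'|^{-3}$. Splitting $f$ into a near and a far part, we get
\begin{equation}\label{eq:local}
[\nabla\varphi_f]_x\lesssim\int_{\R^2}\frac{[f]_{x'}}{(1+|x-x'|)^3}\dd x' .
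\end{equation}
Since $\varphi_m$ is harmonic outside the film, its traces from inside satisfy
\begin{equation}\label{eq:trans}
m_3-\partial_z\varphi_m=|D|\varphi_m\qquad\text{at }z=t/2 .
\end{equation}

For $\mu>0$ and functions on $T$ define
\[
Y_\mu(v;g)=\int_T(g-v)^2+\mu^{-2}|\nabla v|^2,\qquad \|v\|_\mu^2=Y_\mu(v;0).
\]
The identity $|k|=\frac2\pi\int_0^\infty\frac{k^2}{k^2+\mu^2}\dd\mu$ gives $\int_Tg|D|g=\frac2\pi\int_0^\infty\min_vY_\mu(v;g)\dd\mu$. This leads to our basic lower bound.

\begin{lemma}\label{lem:dual}
Let $m\in H^1(\Omega;\Sp^3)$ and $\rho,\psi\in H^1(\Omega)$, with $\psi$ odd in $z$. Let $g=\frac2t\psi(\cdot,t/2)$, and let $(v_\mu)_{\mu>0}$ be a measurable family in $H^1(T)$. Then $\E(m)\ge\int_T\Lc(m,\rho,\psi,v)$, where
\begin{align*}
\Lc(m,\rho,\psi,v)={}&\av{|\nabla m_n|^2+|\partial_zm'|^2+Q|m_\perp|^2-2m'\cdot\nabla'\rho-\rho^2+2m\cdot\nabla\psi-|\nabla\psi|^2}\\
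&-\frac t\pi\int_0^\infty\big((g-v_\mu)^2+\mu^{-2}|\nabla v_\mu|^2\big)\dd\mu .
\end{align*}
\end{lemma}

\begin{proof}
We have $\int|\nabla'm'|^2\ge\int(\nabla'\cdot m')^2\ge\int(-2m'\cdot\nabla'\rho-\rho^2)$. Extend $\psi$ harmonically outside the film, where it then has Dirichlet energy $\frac{t^2}2\int_Tg|D|g$. Now use $\int|\nabla\varphi_m|^2\ge2\int_\Omega m\cdot\nabla\psi-\int_{T\times\R}|\nabla\psi|^2$.
\end{proof}

Finally we recall normal coordinates. A \emph{wall system} is the boundary $\Gamma$ of a smooth open subset of $T$. Its length is $|\Gamma|$, and $d$ denotes the signed distance from $\Gamma$, positive in the set. We allow $\Gamma=\emptyset$, in which case $d=\pm\infty$. Let $\nu=\nabla d$ on $\Gamma$. We choose the sign of the curvature $\kappa$ so that $(y,s)\mapsto y+s\nu(y)$ has Jacobian $1+\kappa s$. Let $b_\pm(y)$ be the largest $s$ with $d(y\pm s\nu)=\pm s$. If $\Gamma\neq\emptyset$, the \emph{normal segments} $\{y\pm s\nu:0<s<b_\pm(y)\}$ are disjoint and cover almost all of $T$. For almost every $s>0$ the set $\{|d|=s\}$ has length
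\[
\ell_\Gamma(s)=\sum_\pm\int_{\{b_\pm>s\}}(1\pm\kappa s)\dd y .
\]
We will use the quantities
\[
\delta_\Gamma(s)=2|\Gamma|-\ell_\Gamma(s)=\sum_\pm\int_{\{b_\pm\le s\}}(1\pm\kappa s)\dd y,\qquad \beta(s)=\sum_\pm|\{b_\pm\le s\}|,\qquad K=\int_\Gamma\kappa^2 .
\]
Since $2|\kappa s|\le1+\kappa^2s^2$, they satisfy
\begin{equation}\label{eq:beta}
\tfrac12\beta(s)-s^2K\le\delta_\Gamma(s)\le\tfrac32\beta(s)+s^2K .
\end{equation}

\section{Regularity and symmetry properties, uniformly with respect to $t$}

It is known that stability improves the regularity of harmonic maps into spheres and hemispheres \cite{SU}. We need a version for \eqref{eq:EL} with constants independent of $t$ and $T$.

\begin{lemma}\label{lem:reg}
Let $m$ be an equilibrium. For every $j\ge0$ there is $C_j=C_j(Q)$ such that in $\Omega$
\[
\|\nabla'^jm\|_{C^{1,1/2}}+\|\nabla'^j\nabla\varphi_m\|_\infty+\|\nabla'^j\Lambda\|_\infty\le C_j,\qquad|\partial_z\nabla'^jm|\le C_jt .
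\]
If $m$ is symmetric, then $|m'|+|\nabla m'|+|\nabla\varphi_m-m_3e_3|\lesssim t$ in $\Omega$.
\end{lemma}

\begin{proof}
By \eqref{eq:local}, $[\nabla\varphi_m]_x\lesssim1$. Then \eqref{eq:S} with a horizontal cutoff gives $[\nabla m]_x\lesssim1$. Horizontal derivatives commute with $m\mapsto\nabla\varphi_m$, and $\partial_z^2\varphi_m=\dv m-\Delta'\varphi_m$ in $\Omega$. Hence $f=Qm_\perp+\nabla\varphi_m$ satisfies $[f]_x+[\nabla f]_x\lesssim1$. Extend all components of $m$ and $f$, and $\Lambda$, from the film to $\R^3$ by repeated even reflection. Then $-\Delta m=\Lambda m-f$ and \eqref{eq:S} hold in $\R^3$, and $m,f$ are bounded in $H^1$ on unit balls.

Let a superscript $a$ denote translation by $a\in\R^3$, $|a|\le 1$. Put $w=m^a-m$ and let $\xi$ be a unit-scale cutoff. Since $m^a\cdot w=-m\cdot w=|w|^2/2$, testing the difference of the equations with $\xi^2w$ gives
\[
\int|\nabla(\xi w)|^2\le\int\tfrac12(\Lambda+\Lambda^a)\xi^2|w|^2+C|a|^2\le\int|\nabla(\xi|w|)|^2+C|a|^2 ,
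\]
where the second step is \eqref{eq:S}. Thus $\int\xi^2(|\nabla w|^2-|\nabla|w||^2)\lesssim|a|^2$. The vector $p=m^a+m$ is orthogonal to $w$ and has length at most $2$. Therefore
\[
|\partial_iw|^2-(\partial_i|w|)^2\ge\tfrac14(\partial_iw\cdot p)^2=\tfrac14(w\cdot\partial_ip)^2 .
\]
Take $a=\eps e_i$, divide by $\eps^2$ and apply Fatou's lemma. This gives $\int\xi^2|\partial_im|^4\lesssim1$ for $i=1,2,3$.

We now bootstrap on unit balls. From $\Delta m\in L^2$ we get $\nabla m\in L^6$, so $\Delta m\in L^3$ and $\nabla m\in L^{12}$. Hence $m$ is bounded in $W^{2,6}\subset C^{1,1/2}$. If $\nabla'^im$ is bounded in $W^{2,6}$ for $i\le j$, then $\nabla'^if$ is bounded in $H^1\subset L^6$ for $i\le j+1$, as above. So $\Delta\nabla'^{j+1}m$ is bounded in $L^6$, which closes the induction. Bounds in $H^1$ on all horizontal derivatives of $f$ imply bounds in $L^\infty$. The equation then bounds $\partial_z^2\nabla'^jm$, and the Neumann condition gives $|\partial_z\nabla'^jm|\le C_jt$.

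If $m$ is symmetric, then $m'$, $\varphi_m$ and their horizontal derivatives are odd in $z$, hence $O(t)$. By \eqref{eq:trans}, $\partial_z\varphi_m-m_3=O(t)$ at $z=t/2$. The $z$-derivative of this quantity is $\nabla'\cdot m'-\Delta'\varphi_m$, which is bounded.
\end{proof}

\begin{lemma}\label{lem:sym}
Let $m$ be a minimizer of $\E$ in $H^1(\Omega;\Sp^3)$, and let $m'=m'_o+m'_e$ be the splitting into odd and even parts in $z$. Then $m'_e=\xi_0\tau$, where $\xi_0\ge0$ and $\tau$ is a constant unit vector, and $\nabla'\cdot m'_e=0$. Moreover
\[
m^{\rm sym}=\big(m'_o,\ m_3,\ (m_4^2+\xi_0^2)^{1/2}\big)
\]
is a symmetric minimizer.
\end{lemma}

\begin{proof}
The map $\check m(x,z)=(-m',m_n)(x,-z)$ is also a minimizer. Let $w=m-\check m$, and let $\bar\Lambda$ be the mean of the two multipliers. Testing the difference of the equations with $w$, we find
\[
\int_\Omega|\nabla w|^2+Q|w_\perp|^2-\bar\Lambda|w|^2+\int_{T\times\R}|\nabla\varphi_w|^2=0 .
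\]
The contribution of $w'=2m_e'$ to the first integral is nonnegative by \eqref{eq:S}. Since $w_n$ is odd in $z$, its contribution is at least $(t^{-2}-C)\int|w_n|^2$. Hence $w_n=0$, $\nabla\varphi_w=0$, and $w_1,w_2$ lie in the kernel of the nonnegative Neumann operator $-\Delta+Q-\bar\Lambda$. This kernel is trivial or spanned by a positive function, which proves the claims about $m'_e$.

Since $|m'|$ is even in $z$, we have $m'_o\cdot m'_e=0$, so $|m^{\rm sym}|=1$. Passing from $m$ to $m^{\rm sym}$ preserves the anisotropy and the stray field, and does not increase the exchange energy.
\end{proof}

\section{The one-dimensional problem}\label{sec:1D}

Here we construct the optimal stripes. They depend on one horizontal variable $s$, and on $z$. For $H>0$ let $\mathcal C_H$ be the set of symmetric maps $M=(M_1,0,M_3,M_4)\in H^1_{\rm loc}(\R\times\bar I;\Sp^3)$ such that
\[
(M_1,M_3,M_4)(-s,z)=(M_1,-M_3,M_4)(s,z),\quad (M_1,M_3,M_4)(2H-s,z)=(-M_1,M_3,M_4)(s,z).
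\]
These maps are $4H$-periodic. We write $e(M)$ for the energy per unit area and $N=(M_3,M_4)$. The Bloch wall corresponds to
\[
N^0(s)=(\tanh qs,\sech qs),\qquad M^0=(0,0,N^0),\qquad\Lambda^0(s)=1+2q^2\sech^2qs .
\]

\begin{lemma}\label{lem:1D}
There exist $H>0$ and an equilibrium $M\in\mathcal C_H$ with $M_4>0$ such that $\theta\mapsto e(M(\theta\,\cdot,\cdot))$ has a local minimum at $\theta=1$. They satisfy
\begin{equation}\label{eq:asym}
H=(1+o(1))H_0,\quad H_0=\frac{\pi^2e^{-\gamma_E}}{4q}e^{2\pi q/t},\qquad e(M)=1-(1+o(1))\frac{t}{\pi H}.
\end{equation}
Moreover $M-M^0$, each of its $s$-derivatives, and $\Lambda_M-\Lambda^0$ are $o(1)$ uniformly on $[-H,H]\times I$, where $\Lambda_M$ is the multiplier of $M$.
\end{lemma}

\begin{proof}
\textbf{Step 1.} In this proof $\|f\|^2=\int_0^H\av{|f|^2}$. For $M\in\mathcal C_H$ write $u=\av{M_3}=\sin\vartheta$ with $|\vartheta|\le\pi/2$, and set
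\[
\El(u)=\int_0^H\vartheta'^2+q^2\cos^2\vartheta,\qquad \Ed(u)=\int_0^Hu\Big(1-\frac{1-e^{-t|D|}}{t|D|}\Big)u .
\]
A Fourier computation shows that the stray field energy of $ue_3$ per quarter period is $\|u\|^2-\Ed(u)$. The field $f=(M_1,0,M_3-u)$ has zero vertical mean, so $\|f\|\le t\|\partial_zM\|$. Since the stray field is an orthogonal projection, the stray field energy of $M$ per quarter period is at least
\[
\|M_3\|^2-\Ed(u)-2\Ed(u)^{1/2}\|f\|-\|f\|^2 .
\]
Also $\cos\vartheta=\av{|M-ue_3|^2}^{1/2}$, which gives $\av{|\partial_sM|^2}\ge\vartheta'^2$ and $\av{1-M_3^2}\ge\cos^2\vartheta-\av{|f|^2}$. Absorbing the terms in $f$ into $\|\partial_zM\|^2$, we obtain
\begin{equation}\label{eq:1Dlow}
H(e(M)-1)\ge\El(u)-(1+4t^2)\Ed(u).
\end{equation}
For $M=(0,0,\sin\vartheta,\cos\vartheta)$ the left-hand side equals $\El(u)-\Ed(u)$.

\textbf{Step 2.} Let $u^0=\tanh qs$ on $[0,H]$, extended by the symmetries. Then $\El(u^0)\le2q$. We expand $u^0$ in the functions $\sin(j\pi s/2H)$, $j$ odd, and use $\int_0^\infty q\sech^2(qs)\cos(ks)\dd s=\frac{\pi k/2q}{\sinh(\pi k/2q)}$. Uniformly for $H\ge1/t$ this gives
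\[
\Ed(u^0)=\frac{2t}\pi\sum_{j\ \rm odd}\frac{x_j^2}{j\sinh^2x_j}+o(t),\qquad x_j=\frac{\pi^2j}{4qH}.
\]
Now $2\sum_{j\le J,\ j\,\rm odd}1/j=\log2J+\gamma_E+O(1/J)$ and $\int_\eps^\infty x\sinh^{-2}x\dd x=1-\log2\eps+O(\eps^2)$. With $X=H/H_0$ it follows that
\[
\Ed(u^0)=\frac t\pi\Big(\log\frac{4qH}{\pi^2}+\gamma_E+1+o(1)\Big)=2q+\frac t\pi\big(1+\log X+o(1)\big).
\]
In particular, for $H=H_0$ the extension of $M^0|_{[0,H]}$ has $e-1\le-(1-o(1))t/(\pi H_0)$.

\textbf{Step 3.} We minimize $e(M)$ over all $H\ge1/t$ and $M\in\mathcal C_H$ with $\|u-u^0\|\le1$. For such $M$,
\[
\El(u)\ge2q\max|u|\ge2q-CH^{-1/2},\qquad|\Ed(u)-\Ed(u^0)|\lesssim t\|u-u^0\|(1+\El(u)).
\]
The second bound holds because the multiplier in $\Ed$ is at most $t|k|/2$. If $M$ is at least as good as the competitor of Step 2, then \eqref{eq:1Dlow} yields
\begin{equation}\label{eq:X}
\El(u)-2q-Ct\|u-u^0\|(1+\El(u))\le\frac t\pi\Big(1+(1+4t^2)\log X-(1-o(1))X+o(1)\Big).
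\end{equation}
The left-hand side is at least $-C\sqrt t$. Hence $|\log X|\lesssim t^{-1/2}$, and then $\El(u)\le2q+C\sqrt t$. So $H$ stays in a compact subset of $(1/t,\infty)$, and a minimizer $(H,M)$ exists. We may take $M_4\ge0$.

Next we show that $\|u-u^0\|\to0$. We have $\vartheta(0)=0$ and $\int_0^H\cos^2\vartheta\le C$. So for each $\eps>0$, $|u|$ reaches $1-\eps$ within a distance $S_\eps$ independent of $t$. This leaves at most $2q\eps+o(1)$ of $\El$ for the interval $[S_\eps,H]$. Consequently $u$ keeps its sign there, $\int_{S_\eps}^H(1-|u|)^2\lesssim\eps+o(1)$, and local limits of $u$ are the optimal half-walls $\pm\tanh qs$. The constraint selects the sign $+$, which proves the claim.

Since $H$ is exponentially large, the left-hand side of \eqref{eq:X} is now at least $-o(t)$. This forces $X\to1$, and \eqref{eq:asym} follows.

\textbf{Step 4.} Both constraints are inactive. Thus $M$ is a local minimizer under dilations, and \eqref{eq:EL} and \eqref{eq:S} hold for variations which respect the symmetries. The general case follows by averaging the test field, respectively $\xi^2$, over the symmetry group. So $M$ is an equilibrium. Lemma \ref{lem:reg} and interpolation give the uniform convergence. The strong maximum principle gives $M_4>0$.
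\end{proof}

From now on $H$ and $M$ are those of Lemma \ref{lem:1D}. We put $e^*=e(M)$, $h^*=2H$, and note that $t\log H\to2\pi q$. Let
\[
\Psi=\varphi_M,\qquad g=\tfrac2t\Psi(\cdot,t/2),\qquad V_\mu=(1-\mu^{-2}\partial_s^2)^{-1}g .
\]
These functions are odd about $s=0$ and even about $s=H$. We also set
\[
\sigma(s)=\sgn\sin\frac{\pi s}{2H},\qquad\omega(s)=1+\dist(s,2H\Z),\qquad V^0_\mu=(1-\mu^{-2}\partial_s^2)^{-1}\sigma .
\]
On $[0,H]$ one has $V^0_\mu(s)=1-\cosh(\mu(H-s))/\cosh\mu H$.

\begin{lemma}\label{lem:decay}
For $1\le j\le3$,
\[
|M_1|+[\partial_s\Psi]_s\lesssim\omega^{-2},\qquad|\partial_s^jM_1|+|g'|\lesssim\omega^{-7/4},\qquad|\partial^j_sN|\lesssim\omega^{-7/2},\qquad|g-\sigma|\lesssim\omega^{-1}.
\]
\end{lemma}

\begin{proof}
Where $\omega\ge C$ we have $Q-\Lambda_M\ge q^2/2$ and $M_3=\sigma(1-M_1^2-M_4^2)^{1/2}$, with $|M_3|\geq1/2$. The maximum principle gives $M_4\lesssim e^{-c\omega}$.

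Let $X=\sup\omega^2|M_1|$. Then $|M_1|+|M_3-\sigma|\lesssim(1+X)\omega^{-2}$. The potential of $\sigma e_3$ has $s$-derivative
\[
\frac1\pi\sum_{i\in\Z}(-1)^i\int_I\frac{z-z'}{(s-2iH)^2+(z-z')^2}\dd z',
\]
which is $O(\omega^{-2})$ in the film for $\omega\ge2$. Applying \eqref{eq:local} to $M-\sigma e_3$, and Lemma \ref{lem:reg} near the walls, we get $[\partial_s\Psi]_s\lesssim(1+X)\omega^{-2}$. The same bound then holds for $[f]_s$, where $f=-\Delta M_1=(\Lambda_M-Q)M_1-\partial_s\Psi$.

Expand $M_1$ and $f$ in the functions $\sin k_iz$, $k_i=(2i+1)\pi/t$, and convolve each coefficient of $f$ with $e^{-k_i|s|}/2k_i$. This gives
\[
|M_1(s,z)|\lesssim\sum_{i\ge0}k_i^{-3/2}\sup_{s'}e^{-|s-s'|}[f]_{s'}\lesssim t^{3/2}(1+X)\,\omega(s)^{-2}.
\]
Hence $X\lesssim1$. All $s$-derivatives of $M$ are bounded, so interpolation on unit intervals gives $|\partial^j_sM_1|+|\partial_s^jM_4|\lesssim\omega^{-7/4}$, and in fact exponential decay for $\partial_s^jM_4$. The formula for $M_3$ then gives the bound on $\partial_s^jN$.

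Finally, the logarithmic potential gives $g(s)=\int_\R\av{\mathsf k_1(s-s',\cdot)M_1(s',\cdot)+\mathsf k_3(s-s',\cdot)M_3(s',\cdot)}\dd s'$. Here, with $y=t/2-z$ and using that $M_1$ is odd in $z$,
\[
\mathsf k_1=\frac1{2\pi}\Big(\frac s{s^2+y^2}-\frac s{s^2+(t-y)^2}\Big),\qquad \mathsf k_3=\frac1\pi\frac y{s^2+y^2}.
\]
The function $\av{|\mathsf k_1|+|\mathsf k_3|}$ has bounded integral and is $O(s^{-2})$ for $|s|\ge1$, and $\int\mathsf k_3\dd s=1$. The bounds on $g'$ and $g-\sigma$ follow.
\end{proof}

\begin{lemma}\label{lem:V}
On $[0,H]$ we have $|V_\mu'|\lesssim1$ for all $\mu>0$, and
\begin{align}
&|V_\mu-V_\mu^0|+\mu^{-1}|(V_\mu-V_\mu^0)'|\lesssim\omega^{-1}&&\text{if }\mu\le1,\label{eq:V1}\\
&|V_\mu'|\lesssim\mu e^{-\mu s/2}+\omega^{-7/4}&&\text{if }\mu H\ge1,\label{eq:V2}\\
&-V_\mu''\asymp H^{-2},\quad V_\mu'\asymp(H-s)H^{-2},\quad|V_\mu'''|\lesssim H^{-3}&&\text{if }1\le\mu H\le2,\ s\ge H/4.\label{eq:V3}
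\end{align}
\end{lemma}

\begin{proof}
We have $V_\mu'=\frac\mu2e^{-\mu|\cdot|}*g'$, which is bounded. To get \eqref{eq:V2}, split the convolution according to whether $s'$ is within $s/2$ of $2H\Z$ or not.

Next, $V_\mu-V_\mu^0=\int_0^HG(s,s')(g(s')-1)\dd s'$, where $G$ is symmetric and
\[
G(s,s')=\frac{\mu\sinh(\mu s')\cosh(\mu(H-s))}{\cosh\mu H}\qquad\text{for }s'\le s .
\]
We have $|G|+\mu^{-1}|\partial_sG|\lesssim\mu e^{-\mu|s-s'|}$. For $s'\le s$ the same holds with an extra factor $\mu s'$. So the range $s'\ge s/2$ contributes $O(1/\omega(s))$, and the range $s'\le s/2$ contributes $O(\mu^2se^{-\mu s/2})=O(1/\omega(s))$. This is \eqref{eq:V1}.

Finally, \eqref{eq:V3} follows from $V_\mu''=\mu^2(V_\mu-g)$, from \eqref{eq:V1} and Lemma \ref{lem:decay}, and from $V_\mu'(H)=0$.
\end{proof}

We record a consequence of Maxwell's equations. We have $\dv(M-\nabla\Psi)=0$ in the film and $|D|g=\frac2\pi\int_0^\infty(g-V_\mu)\dd\mu$. Integrating by parts in $z$ and using \eqref{eq:trans}, we get for every $s$ and every odd function $\xi(z)$
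\begin{equation}\label{eq:flux}
\av{(M_3-\partial_z\Psi)\xi'}=\av{\xi\,\partial_s(M_1-\partial_s\Psi)}+\frac2\pi\xi(t/2)\int_0^\infty(g-V_\mu)\dd\mu .
\end{equation}
The next lemma is the conservation law on which the proof rests. Put $c_\mu(s)=2\mu^{-2}V_\mu'(s)^2$.

\begin{lemma}\label{lem:ham}
One has $\Lc(M,\partial_sM_1,\Psi,V)(s)=e^*+P(s)$, where
\[
P=2\av{|\partial_sN|^2}-P_1-\frac t\pi\int_0^\infty c_\mu\dd\mu,\qquad P_1=2\av{(\partial_s\Psi)^2-M_1(\partial_s\Psi-\partial_s^2M_1)}.
\]
The function $P$ is even, $P(H)=0$ and $\int_0^HP=0$. Moreover $P_1\ge0$ and $\int_0^HsP_1\dd s\lesssim1$.
\end{lemma}

\begin{proof}
By definition,
\begin{align*}
\Lc-P={}&\av{-|\partial_sM|^2+|\partial_zM|^2+Q|M_\perp|^2+2M_3\partial_z\Psi+(\partial_s\Psi)^2-(\partial_z\Psi)^2}\\
&-\frac t\pi\int_0^\infty\big((g-V_\mu)^2-\mu^{-2}V_\mu'^2\big)\dd\mu .
\end{align*}
We use \eqref{eq:EL}, $M\cdot\partial_sM=0$ and the equation for $V_\mu$. Half the derivative of this expression is then
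\[
\av{(M_3-\partial_z\Psi)\partial_z\partial_s\Psi-\partial_s\Psi\,\partial_s(M_1-\partial_s\Psi)}-\frac t\pi g'\int_0^\infty(g-V_\mu)\dd\mu,
\]
which vanishes by \eqref{eq:flux} with $\xi=\partial_s\Psi$. So $\Lc-P$ is constant.

The mean of $\Lc$ over a period is $e^*$. Dilate $M,\Psi,V$ in $s$ by a factor $\theta$, and take for $\rho$ the $s$-derivative of the dilated $M_1$. By Lemma \ref{lem:dual}, the mean of $\Lc$ is a lower bound for the smooth function $e(M(\theta\,\cdot,\cdot))$, with equality at $\theta=1$. Its derivative there is the mean of $P$, which therefore vanishes. Hence the constant is $e^*$.

The symmetries show that $P$ is even and $P(H)=0$. By \eqref{eq:EL},
\[
P_1=2\av{(\partial_s\Psi)^2+(\partial_zM_1)^2+(Q-\Lambda_M)M_1^2},
\]
which is nonnegative because $M_1$ is odd in $z$ and $t$ is small. By Lemma \ref{lem:decay}, $\int_{s}^{s+1}P_1\lesssim\omega(s)^{-15/4}$.
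\end{proof}

\section{Rigidity, stability and preliminary lemmas}\label{sec:rig}

We begin with the classical inequality for parallel curves \cite{Sz,Ha}, and recall its proof. Let $U$ be a component of the complement of a nonempty wall system $\Gamma$, with Euler characteristic $\chi_U$. Let $\ell_U$ be the contribution of $U$ to $\ell_\Gamma$, and put
\[
\delta_U(s)=|\partial U|-2\pi\chi_Us-\ell_U(s),\qquad\delta_\Gamma^+=\sum_U(\delta_U)_+,\qquad\delta^+_\emptyset=0 .
\]
A null-homotopic component $\gamma$ of $\Gamma$ is called a \emph{loop}. It bounds a disc $D_\gamma$, and we call $r_\gamma=|\gamma|/2\pi$ its \emph{radius}.

\begin{lemma}\label{lem:par}
For every wall system $\Gamma$ the following hold.
\begin{enumerate}[(i)]
\item $\delta^+_\Gamma(s)-2\pi\sum_{\rm loops}(s-r_\gamma)_+\le\delta_\Gamma(s)\le\delta_\Gamma^+(s)$.
\item If $s\le s'$ and all loops have radius at least $2s'$, then $\delta^+_\Gamma(s)\le2\delta_\Gamma^+(s')$.
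\item For almost every $s$, the inner and outer parallels of a single loop at distance $s$ have lengths at most $2\pi(r_\gamma-s)_+$ and $2\pi(r_\gamma+s)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We claim that $\delta_U$ is nondecreasing up to the inradius of $U$. Let $F$ be a finite $\eps$-dense subset of $\partial U$, and let $s>\eps$ be smaller than the inradius. The nonempty set $U_s=\{x\in U:\dist(x,F)>s\}$ is bounded by concave circular arcs. Its perimeter $\ell$ is continuous and piecewise smooth in $s$. If $\alpha_i\in(0,\pi)$ are its exterior angles, the Gauss--Bonnet theorem gives
\[
\ell'=\ell/s-\textstyle\sum_i2\tan(\alpha_i/2)\le\ell/s-\sum_i\alpha_i=-2\pi\chi_{U_s}.
\]
Each component of $\bar U\setminus U_s$ meets both $\partial U$ and $\partial U_s$, so it has nonpositive Euler characteristic. Hence $\chi_{U_s}\ge\chi_U$, and $|U_s|-\pi\chi_Us^2$ is convex. Letting $\eps\to0$ proves the claim, since $\ell_U$ is right continuous.

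Now $\delta_U(0+)=0$, and $\ell_U=0$ from the inradius on. If $\chi_U\le0$, then $\delta_U$ is nonnegative and nondecreasing on $(0,\infty)$. Otherwise $U$ is a disc, and $\delta_U(s')\ge\min\{\delta_U(s),|\partial U|-2\pi s'\}$ for $0\le s\le s'$. Since $\sum_U\chi_U=0$, we have $\delta_\Gamma=\sum_U\delta_U$. All three statements follow.
\end{proof}

The next lemma fixes the parameter $\lambda$.

\begin{lemma}\label{lem:coer}
There is $\lambda=\lambda(Q)>0$ such that, for all $v=(v_3,v_4)\in H^1(\R;\R^2)$,
\[
\int_\R\big(|\partial_sv|^2+v_3^2+Qv_4^2-\Lambda^0|v|^2\big)+2\lambda v_3(0)\int_\R\partial_sN^0\cdot v\ \ge\ c\|v\|_{H^1}^2-C\int_\R(v\cdot N^0)^2 .
\]
\end{lemma}

\begin{proof}
Write $v=\xi\,(\sech qs,-\tanh qs)+\xi_1N^0$. Up to an error $O(\|\xi_1\|_{L^2}\|v\|_{H^1})$, the left-hand side equals
\[
\int\xi_1'^2+\int\big(\xi'^2+q^2(1-2\sech^2qs)\xi^2\big)+2\lambda q\,\xi(0)\int\xi\sech qs .
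\]
The operator in the second integral is nonnegative, and $0$ is a simple isolated eigenvalue with eigenfunction $\sech qs$. So this integral is at least $c\|\tilde\xi\|^2_{H^1}$, where $\tilde\xi=\xi-\xi(0)\sech qs$. The last term is at least $4\lambda\xi(0)^2-C\lambda|\xi(0)|\|\tilde\xi\|_{L^2}$. It suffices to take $\lambda$ small.
\end{proof}

\begin{proposition}[Local rigidity]\label{prop:rig}
There is $r_*=r_*(t)\le1/t$, tending to infinity as $t\to0$, with the following property. For every torus $T$ and every symmetric minimizer $m$ with $m_4\ge0$ there is a wall system $\Gamma$ such that
\[
b_\pm\ge r_*,\qquad|\kappa|\le\frac1{2r_*},\qquad\sup_\Omega|m-M^0(d)|=o(1),\qquad\kappa=-\lambda\av{m_3}\ \text{ on }\Gamma .
\]
\end{proposition}

\begin{proof}
\textbf{Step 1.} Take any sequence of such minimizers with $t\to0$, lifted to the plane and arbitrarily translated. By Lemma \ref{lem:reg}, a subsequence converges locally, with all horizontal derivatives, to a map $(0,0,\sin\vartheta,\cos\vartheta)$ on $\R^2$. Here $|\vartheta|\le\pi/2$ and $\Delta\vartheta=-q^2\sin\vartheta\cos\vartheta$.

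The second variation of $\E$ in the direction $v=\xi(x)(0,0,m_4,-m_3)$ is nonnegative, and $\int|\nabla\varphi_v|^2\le\int_\Omega v_3^2$. With Lemma \ref{lem:reg} this gives
\[
\int(1+Ct)|\nabla\xi|^2+\big(q^2\av{m_3^2-m_4^2}+Ct\big)\xi^2\ge0 .
\]
As with \eqref{eq:S}, this extends to compactly supported $\xi$ on $\R^2$. In the limit, $\int|\nabla\xi|^2-q^2\xi^2\cos2\vartheta\ge0$.

We now use the stable form of De Giorgi's conjecture in the plane \cite{BCN,GG,FSV}. It states that if $f$ is smooth, and $\vartheta$ is a bounded solution of $\Delta\vartheta=f(\vartheta)$ in $\R^2$ with $\int|\nabla\xi|^2+f'(\vartheta)\xi^2\ge0$ for all $\xi\in C_c^\infty$, then $\vartheta$ depends on one Euclidean variable only. For our equation, the zero solution and the nonconstant periodic solutions are unstable. Hence $\sin\vartheta$ is $\pm1$ or $\tanh q(x\cdot\nu-s_0)$.

\textbf{Step 2.} Let $u=\av{m_3}$. By Step 1 and a diagonal argument, on every ball of a suitable radius tending to infinity, $u$ is $o(1)$-close in $C^4$ to one of these limits. Hence $\Gamma_0=\partial\{u>0\}$ is a wall system. Its curvature $\kappa_0$ and the derivative of $\kappa_0$ are $o(1)$, its normal segments have lengths tending to infinity uniformly, and $\partial_\nu u=q+o(1)$ on $\Gamma_0$. Also $m-M^0(d_0)=o(1)$, where $d_0$ is the signed distance from $\Gamma_0$.

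We look for $\Gamma$ as the normal graph of a function $f$ over $\Gamma_0$. The equation $\kappa+\lambda u=0$ takes the form $-f''+\lambda qf=\Phi(f)$. Here $\Phi(0)=-\kappa_0$, and $\Phi:C^2\to C^0$ has Lipschitz constant $o(1)+O(\eps)$ on the ball of radius $\eps$. The inverse of $-\partial^2+\lambda q$ is bounded from $C^0$ to $C^2$, whatever the lengths of the components of $\Gamma_0$. The contraction principle gives a solution with $\|f\|_{C^2}=o(1)$, and it is smooth by the equation. Its graph has all the stated properties.
\end{proof}

For the rest of this section we fix $m$ and $\Gamma$ as in Proposition \ref{prop:rig}. Let $\bar d=\max\{-H,\min\{d,H\}\}$, and put $\nabla d=0$ where $|d|\ge H$. We transplant the optimal stripes to $\Gamma$ by setting
\[
M^\Gamma=\big(M_1(\bar d,z)\nabla d,\ N(\bar d,z)\big),\qquad w=m-M^\Gamma,\qquad\|w\|^2=\int_T\av{|\nabla w_n|^2+|w|^2}.
\]
The field $w'$ is odd in $z$. It may jump where normal segments end, but we never differentiate it horizontally. Since $M_1(\pm H,z)=0$, we have $|M^\Gamma|=1$. Since $M_3(0,z)=0$, we have $\kappa=-\lambda\av{w_3}$ on $\Gamma$. Therefore
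\begin{equation}\label{eq:w}
2w\cdot M^\Gamma=-|w|^2,\qquad\sup|w|=o(1),\qquad K\lesssim\|w\|^2 .
\end{equation}

For $F\in C^1([-H,H])$ and $\xi\in H^1(T)$ define
\[
\Rc[F](\xi)=\int_TF(\bar d)\nabla d\cdot\nabla\xi+F'(\bar d)\xi .
\]
If $F$ and $\xi$ are vector valued and depend on $z$, we also sum over components and average in $z$. If $F(\bar d)$ or $\xi$ vanishes on $\{|d|\ge r_*/2\}$, integration by parts in normal coordinates gives
\begin{equation}\label{eq:Rnear}
\Rc[F](\xi)=-\int_\Gamma\kappa(y)\int_{-r_*}^{r_*}F(s)\,\xi(y+s\nu)\dd s\dd y .
\end{equation}
Let $R\ge1$ be a large parameter. Our constants do not depend on it. Choose smooth even functions $\chi,\tilde\chi\ge0$ with $\chi^2+\tilde\chi^2=1$, such that $\chi=1$ on $[0,R]$, $\chi=0$ on $[2R,\infty)$, and their first two derivatives are $O(1/R)$. Set
\[
\Qc(w)=\int_T\av{|\nabla w_n|^2+|\partial_zw'|^2+Q|w_\perp|^2-\Lambda_M(\bar d,z)|w|^2}.
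\]

\begin{proposition}[Local stability]\label{prop:stab}
There are $c_0,R_0>0$, depending only on $Q$, such that for $R\ge R_0$ and $t$ small depending on $R$,
\[
\Qc(w)+\int_T\chi(d)^2\av{w_3}^2+2\Rc[\chi\partial_sN](w_n)\ge c_0\|w\|^2 .
\]
\end{proposition}

\begin{proof}
Apply \eqref{eq:Rnear} to the last term. By Lemma \ref{lem:1D} and \eqref{eq:w}, we may replace $\Lambda_M(\bar d,z)$ by $\Lambda^0(d)$ and $\partial_sN$ by $\partial_sN^0$, at a cost $o(1)\|w\|^2$. The form then splits into the contributions of $v=\av{w_n}$ and of $w-\av w$. The latter is at least $\frac12\|w-\av w\|^2$, by the Poincar\'e inequality on $I$. The former is
\[
\int_T\big(|\nabla v|^2+\chi^2v_3^2+Qv_4^2-\Lambda^0|v|^2\big)+2\lambda\int_\Gamma v_3\int\chi\,\partial_sN^0\cdot v\dd s\dd y .
\]
We have $|\nabla v|^2\ge|\nabla(\chi v)|^2+|\nabla(\tilde\chi v)|^2-CR^{-2}|v|^2$. To $\chi v$ we apply Lemma \ref{lem:coer} on each normal line, noting that the Jacobian is $1+o(1)$ for $|s|\le2R$. On the support of $\tilde\chi$, for $R$ large,
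\[
Qv_4^2-\Lambda^0|v|^2\ge\tfrac12q^2|v|^2-C(v\cdot N^0)^2 .
\]
So the contribution of $v$ is at least $c\|v\|_{H^1}^2-C\int(v\cdot N^0(d))^2$. Finally $|v\cdot N^0(d)|\le o(1)\av{|w|}$ by \eqref{eq:w}.
\end{proof}

Next we estimate the part of $\Rc[\partial_sN]$ away from the walls. It comes from curvature and from normal segments whose length is not $H$. Let $V_\mu(\bar d)+\zeta_\mu$ be the minimizer of $Y_\mu(\,\cdot\,;g(\bar d))$. To measure short segments we use
\[
\Bc=\int_0^HW(s)\beta(s)\dd s,\qquad W(s)=\Big(1-\frac sH\Big)^2\max\{s,r_*\}^{-4}.
\]
The weight $W$ is decreasing, and $\int_0^H(1+s^2)W=o(1)$. By Fubini's theorem,
\begin{equation}\label{eq:B}
\sum_\pm\int_\Gamma b_\pm^{-3}(1-b_\pm/H)_+^3\lesssim\Bc .
\end{equation}

\begin{lemma}\label{lem:far}
For every $\mu\in[1/H,2/H]$,
\[
\big|\Rc[(1-\chi)\partial_sN](w_n)\big|\lesssim\|w\|\big(R^{-1}\sqrt K+\sqrt\Bc+H^{-5/2}\|\zeta_\mu\|_\mu\big).
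\]
\end{lemma}

\begin{proof}
The sides $d>0$ and $d<0$ are treated alike. Fix $z$, let $F$ be a component of $(1-\chi)\partial_sN\,1_{s>0}$, and let $\xi$ be the corresponding component of $w_n$. Then $F(H)=0$ and $|F|+|F'|+|F''|\lesssim\omega^{-7/2}$.

Let $\chi_H$ be a cutoff on the scale $H$, equal to $0$ for $s\le H/2$ and to $1$ for $s\ge3H/4$. Put
\[
a=F'(H)/V_\mu''(H)=O(H^{-3/2}),\qquad\tilde F=F-a\chi_HV_\mu' .
\]
The equations for $V_\mu$ and for $V_\mu(\bar d)+\zeta_\mu$ give $\Rc[V_\mu'](\xi)=-\int_T(\nabla\zeta_\mu\cdot\nabla\xi+\mu^2\zeta_\mu\xi)$ for every $\xi\in H^1(T)$. Hence
\[
|a\Rc[\chi_HV'_\mu](\xi)|=|a\Rc[V_\mu'](\chi_H(\bar d)\xi)|\lesssim H^{-5/2}\|\zeta_\mu\|_\mu\|\xi\|_{H^1}.
\]

We have $\tilde F(H)=\tilde F'(H)=0$, and we extend $\tilde F$ by zero for $s>H$. By \eqref{eq:V3}, $|\tilde F'|+|\tilde F''|\lesssim H^{-7/2}$ on $[H/2,H]$. So on this interval $|\tilde F|\lesssim H^{-7/2}\min\{H-s,(H-s)^2\}$. It follows that for all $s>0$
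\[
|\tilde F|+|\tilde F'|\lesssim s^{-2}1_{s\ge R},\qquad\tilde F^2\lesssim s^{-3}(1-s/H)_+^3 .
\]
In normal coordinates, $\Rc[\tilde F](\xi)=\int_\Gamma\int_0^{b_+}\partial_s(\tilde F\xi)(1+\kappa s)\dd s\dd y$. For a given $y$ put
\[
b'=\min\{b_+,1/(2|\kappa|)\},\qquad n(y)^2=\int_0^{b_+}(\xi^2+|\partial_s\xi|^2)(1+\kappa s)\dd s .
\]
On $(0,b')$ the Jacobian lies between $1/2$ and $3/2$. Integration by parts bounds this part of the inner integral by $C(|\tilde F(b')|+R^{-1}|\kappa|)n(y)$. If $b'<b_+$, then $|\tilde F(b')|\lesssim\kappa^2$. In that case the rest of the inner integral is at most
\[
C\Big(\int_{b'}^\infty s^{-4}|\kappa|s\dd s\Big)^{1/2}n(y)\lesssim|\kappa|^{3/2}n(y).
\]
We integrate over $\Gamma$, and use $\sup|\kappa|=o(1)$ and \eqref{eq:B}.
\end{proof}

By Lemma \ref{lem:par}, $\delta_\Gamma$ can be negative on $(0,H)$ only because of loops of radius at most $H$. We now improve the trial functions near such loops. We start with one loop and the sharp profile. Put
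\[
\epsilon_\mu=\sech\mu H,\qquad k(s)=\epsilon_\mu\big(\cosh(\mu(H-s)_+)-1\big),\qquad c^0_\mu=2\mu^{-2}k'^2 .
\]
On $[0,H]$ we have $V_\mu^0=k(0)-k$ and $k+\mu^{-1}|k'|\lesssim e^{-\mu s}$, and
\begin{equation}\label{eq:c0}
(1-V_\mu^0)^2+\mu^{-2}(\partial_sV_\mu^0)^2=\epsilon_\mu^2+c_\mu^0 .
\end{equation}

\begin{lemma}\label{lem:loop}
Let $\gamma$ be a loop of radius $r$ and let $\mu>0$. Let $\sigma_\gamma=-1$ in $D_\gamma$ and $\sigma_\gamma=1$ outside. There is $\alpha\in(0,1)$ such that the Lipschitz function
\[
v_\gamma=\sigma_\gamma\big(k(0)-(1-\alpha\sigma_\gamma)\,k(\dist(\cdot,\gamma))\big)
\]
satisfies $|v_\gamma|\le1-\epsilon_\mu$ and
\[
Y_\mu(v_\gamma;\sigma_\gamma)-\epsilon_\mu^2|T|\le2|\gamma|\int_0^Hc_\mu^0-X_\mu(r),\qquad X_\mu(r)=\frac{c\,r}{\mu(1+\mu r)^2}1_{\mu H\ge1}.
\]
\end{lemma}

\begin{proof}
Both traces of $v_\gamma$ on $\gamma$ equal $\alpha k(0)$, and $|v_\gamma|\le k(0)=1-\epsilon_\mu$. For $s\in[0,H]$ and $x=\mu(H-s)$ let
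\[
a_1=k^2+\mu^{-2}k'^2=2\epsilon_\mu^2\cosh x\,(\cosh x-1),\qquad a_2=2\epsilon_\mu k=2\epsilon_\mu^2(\cosh x-1).
\]
Then $a_1+a_2=c_\mu^0$. The integrand of $Y_\mu(v_\gamma;\sigma_\gamma)$ is $\epsilon_\mu^2+(1-\alpha\sigma_\gamma)^2a_1+(1-\alpha\sigma_\gamma)a_2$. We apply Lemma \ref{lem:par}(iii) and write $(r-s)_+=r-s+(s-r)_+$. This bounds $Y_\mu(v_\gamma;\sigma_\gamma)-\epsilon_\mu^2|T|-2|\gamma|\int c_\mu^0$ by $2\pi(J_1+J_2)$, where
\[
J_1=\int a_1\big(2\alpha^2r-4\alpha s+(1+\alpha)^2(s-r)_+\big),\qquad J_2=\int a_2\big(-2\alpha s+(1+\alpha)(s-r)_+\big).
\]

Let $s_i=\int sa_i/\int a_i$. Both $a_i$ are log-concave, because $\sech^2x<1/(\cosh x-1)$. Tail integrals of log-concave functions are log-concave. So $r\mapsto\log\int a_i(s-r)_+$ lies below its tangent at $r=0$, that is,
\[
\int a_i\,(s-r)_+\le s_ie^{-r/s_i}\int a_i .
\]
Moreover $s_2\le2s_1$. Indeed $a_2(2s)/a_1(s)$ is decreasing, since for $s<H/2$
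\[
-\partial_s\log a_1=\mu\big(\tanh x+\coth\tfrac x2\big)\le2\mu\coth\tfrac{\mu(H-2s)}2=-\partial_s\log a_2(2s).
\]

Put $p=r/s_1$ and $\alpha=1/(1+p)$. Using $e^{-p}\le\alpha$ we get
\[
\frac{J_1}{s_1\int a_1}\le\alpha^2(2+p)\big((2+p)e^{-p}-2\big)\le-\alpha^2p,\qquad\frac{J_2}{s_2\int a_2}\le\alpha\big((2+p)e^{-p/2}-2\big)\le0 .
\]
Thus $J_1+J_2\le-r\alpha^2\int a_1$. If $\mu H\ge1$, then $c1_{s\le1/(2\mu)}\le a_1\le2e^{-2\mu s}$, so $s_1\asymp\int a_1\asymp1/\mu$.
\end{proof}

Let $\Sc$ be the set of loops of $\Gamma$ with radius at most $H$. Given $A\ge4$, let $\Sc_\mu=\{\gamma\in\Sc:\mu r_\gamma\le A\}$. Let $\Gamma_\mu$ be the wall system obtained by deleting these loops from $\Gamma$. Every loop has radius at least $r_*$, so $\Sc_\mu$ is empty for $\mu\ge1$. Define the nonnegative quantities
\[
\Dc=t\int_0^\infty\!\!\int_0^Hc_\mu\,\delta^+_{\Gamma_\mu}\dd s\dd\mu,\qquad\Mc=t\sum_{\gamma\in\Sc}r_\gamma\Big(1+\log\frac H{r_\gamma}\Big).
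\]
Since $t\log H\asymp1$ and $r(1+\log(H/r))$ is increasing on $(0,H]$,
\begin{equation}\label{eq:M}
t\sum_\Sc r_\gamma\le\Mc,\qquad\#\Sc\le o(1)\Mc,\qquad\sum_{\gamma\in\Sc,\ r_\gamma\le\sqrt H}r_\gamma\lesssim\Mc .
\end{equation}

\begin{proposition}\label{prop:loops}
There are $A=A(Q)\geq4$ and Lipschitz functions $\tilde\zeta_\mu$, $0<\mu\le1$, such that
\[
G_\mu=Y_\mu(V_\mu(\bar d);g(\bar d))-Y_\mu(V_\mu(\bar d)+\tilde\zeta_\mu;g(\bar d))
\]
satisfies
\begin{equation}\label{eq:geom}
t\int_0^\infty\!\!\int_0^Hc_\mu\delta_\Gamma\dd s\dd\mu+t\int_0^1G_\mu\dd\mu\ge\Dc+c\Mc .
\end{equation}
Moreover
\begin{equation}\label{eq:tz}
\|\tilde\zeta_\mu\|_\mu^2\lesssim H^2\#\Sc,\qquad t\int_0^1\!\!\int_{\{|d|\le2R\}}\tilde\zeta_\mu^2\dd x\dd\mu\lesssim\Mc .
\end{equation}
\end{proposition}

\begin{proof}
Until $A$ is chosen, the constants do not depend on it.

\textbf{Step 1: combining the loops.} Let $\sigma_0=\sgn d\,\prod_{\gamma\in\Sc_\mu}\sigma_\gamma$, which jumps exactly on $\Gamma_\mu$. Let $v_0=\sigma_0(k(0)-k(\dist(\cdot,\Gamma_\mu)))$. With $i$ running over $\{0\}\cup\Sc_\mu$, define the Lipschitz functions
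\[
v=\Big(\prod_i\sgn v_i\Big)\min_i|v_i|,\qquad\tilde\zeta_\mu=v-V_\mu^0(\bar d).
\]
Almost everywhere $|\nabla v|\le\max_i|\nabla v_i|$. We also have $|\sgn d-v|\le\max_i|\sigma_i-v_i|$. This is clear if every $v_i$ has the sign of $\sigma_i$. If some $v_i$ does not, then $|\sigma_i-v_i|=1+|v_i|\ge1+|v|$.

Since $|\sigma_i-v_i|\ge\epsilon_\mu$ for all $i$, it follows that
\[
Y_\mu(v;\sgn d)-\epsilon_\mu^2|T|\le\sum_i\big(Y_\mu(v_i;\sigma_i)-\epsilon_\mu^2|T|\big).
\]
By \eqref{eq:c0}, the term $i=0$ equals $\int_0^Hc_\mu^0\ell_{\Gamma_\mu}$. Likewise $Y_\mu(V^0_\mu(\bar d);\sgn d)-\epsilon_\mu^2|T|=\int_0^Hc^0_\mu\ell_\Gamma$. Lemma \ref{lem:loop} now gives
\begin{equation}\label{eq:G0}
G_\mu^0:=Y_\mu(V_\mu^0(\bar d);\sgn d)-Y_\mu(v;\sgn d)\ge\int_0^Hc_\mu^0(\delta_{\Gamma_\mu}-\delta_\Gamma)+\sum_{\Sc_\mu}X_\mu(r_\gamma).
\end{equation}

\textbf{Step 2: the size of $\tilde\zeta_\mu$.} In the discs $D_\gamma$, $\gamma\in\Sc_\mu$, we have $|\tilde\zeta_\mu|+\mu^{-1}|\nabla\tilde\zeta_\mu|\lesssim1$. Outside all these discs, $v$ has the sign of $d$ and $V_\mu^0(|\bar d|)\le|v|\le|v_0|$. So there $\tilde\zeta_\mu$ vanishes unless $|d|=\dist(\cdot,\gamma)<H$ for some $\gamma\in\Sc_\mu$, and in that case $|\tilde\zeta_\mu|+\mu^{-1}|\nabla\tilde\zeta_\mu|\lesssim e^{-\mu|d|}$. This gives the first bound in \eqref{eq:tz}. It also gives $\int_{\{|d|\le2R\}}\tilde\zeta_\mu^2\lesssim\sum_{\Sc_\mu}r_\gamma^2$, which implies the second bound once $A$ is fixed.

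\textbf{Step 3: from the sharp profile to the true one.} Put
\[
\Xi_\mu(r)=\int_0^H\Big(\frac{e^{-\mu s}}\omega+\frac1{\omega^2}\Big)(r+s)\dd s,\qquad\text{so that}\qquad\int_0^{A/r}\Xi_\mu(r)\dd\mu\lesssim A\log H\quad(r\ge1).
\]
Expanding the squares and using \eqref{eq:V1} and Lemma \ref{lem:decay},
\[
|G_\mu-G_\mu^0|\lesssim\int_T\frac{|\tilde\zeta_\mu|+\mu^{-1}|\nabla\tilde\zeta_\mu|}{\omega(\bar d)}\lesssim\sum_{\Sc_\mu}\big(\Xi_\mu(r_\gamma)+o(1)r_\gamma^2\big).
\]
Outside the discs we used Step 2 and Lemma \ref{lem:par}(iii). Inside, we used that $D_\gamma$ is almost entirely covered by normal segments of $\Gamma$ contained in it. These have length at least $r_*$, so $\{|d|\le\sqrt{r_*}\}$ occupies a fraction $o(1)$ of the area $|D_\gamma|\le\pi r_\gamma^2$.

Next we claim that $|\delta_\Gamma-\delta_{\Gamma_\mu}|(s)\lesssim\sum_{\Sc_\mu}(r_\gamma+s)$ for almost every $s$. The parallels of $\Gamma$ and $\Gamma_\mu$ at distance $s$ coincide outside the closed $s$-neighbourhoods of the deleted loops. Consider the part of either parallel which lies in the neighbourhood of $\gamma$, and call its length $l$. The Jacobian is affine along normal segments, so on $[s/2,s]$ it is at least half its value at $s$. These half-segments therefore sweep an area of at least $sl/4$. They lie within distance $2s$ of $\gamma$, in a set of area $O(s(r_\gamma+s))$. This proves the claim.

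By \eqref{eq:V1}, $|c_\mu-c_\mu^0|\lesssim e^{-\mu s}/\omega+\omega^{-2}$. Together with \eqref{eq:G0}, this gives
\[
\int_0^Hc_\mu\delta_\Gamma+G_\mu\ge\int_0^Hc_\mu\delta_{\Gamma_\mu}+\sum_{\Sc_\mu}\big(X_\mu(r_\gamma)-C\Xi_\mu(r_\gamma)-o(1)r_\gamma^2\big).
\]
The same inequality holds trivially for $\mu>1$, with $G_\mu=0$.

\textbf{Step 4: integration in $\mu$.} By Lemma \ref{lem:par}(i) and \eqref{eq:V2},
\[
\int_0^Hc_\mu(\delta^+_{\Gamma_\mu}-\delta_{\Gamma_\mu})\le2\pi\sum_{\Sc\setminus\Sc_\mu}\int_0^Hc_\mu(s-r_\gamma)_+\lesssim\mu^{-2}\,\#(\Sc\setminus\Sc_\mu).
\]
Also $\int_0^{2/r}X_\mu(r)\dd\mu\ge cr(1+\log(H/r))$ for $r\le H$. So the left-hand side of \eqref{eq:geom} is at least
\[
\Dc+c\Mc-Ct\sum_\Sc\Big(\frac{r_\gamma}A+A\log H+o(1)Ar_\gamma\Big).
\]
We choose $A$ large, then $t$ small, and conclude by \eqref{eq:M}.
\end{proof}

The last lemma shows that short normal segments are paid for by $\Dc$, $\Mc$ and $K$.

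\begin{lemma}\label{lem:short}
One has $\Bc\le o(1)(\Dc+\Mc+K)$.
\end{lemma}

\begin{proof}
By \eqref{eq:beta}, $\Bc\le2\int_0^HW\delta_\Gamma+o(1)K$. Write $W=W_1+W_2$ with $W_2=\min\{W,W(H^{1/8})\}$. Both parts are nonnegative and nonincreasing, and $W_1$ vanishes beyond $H^{1/8}$. Moreover $\int W_1=o(1)$ and $\int W_2\lesssim H^{-3/8}$.

Neighbourhoods of $\Gamma$ contain those of $\Gamma_\mu$, so $\int_0^s\ell_\Gamma\ge\int_0^s\ell_{\Gamma_\mu}$ for all $s$. Hence, for every $\mu$ and $i=1,2$,
\begin{equation}\label{eq:Wi}
\int W_i\delta_\Gamma\le\int W_i\delta^+_{\Gamma_\mu}+4\pi\Big(\int W_i\Big)\sum_{\Sc_\mu}r_\gamma .
\end{equation}

For $i=1$ take $\mu\in[H^{-1/4},H^{-1/8}]$. The loops of $\Gamma_\mu$ have radius at least $4/\mu$, and $c_\mu\ge c$ on $[1/\mu,2/\mu]$ by \eqref{eq:V1}. Lemma \ref{lem:par}(ii) and \eqref{eq:M} give
\[
\int W_1\delta_\Gamma\le o(1)\Big(\mu\int_0^Hc_\mu\delta^+_{\Gamma_\mu}+\Mc\Big).
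\]
We integrate against $t\dd\mu/\mu$, whose total mass is $\frac t8\log H\asymp1$. This gives $\int W_1\delta_\Gamma\le o(1)(\Dc+\Mc)$.

For $i=2$ take $\mu\in[1/H,2/H]$, so that $\Sc_\mu=\Sc$. By \eqref{eq:V3}, $c_\mu\asymp(1-s/H)^2$ on $[H/4,H]$, and there $W_2\lesssim H^{-4}c_\mu$. For $s\le H/4$ we use Lemma \ref{lem:par}(ii) with $s'\in[H/4,H/2]$. Thus
\[
\int W_2\delta^+_{\Gamma_\mu}\lesssim H^{-3/8}H^{-1}\int_0^Hc_\mu\delta^+_{\Gamma_\mu}.
\]
Averaging \eqref{eq:Wi} over $\mu$ gives $\int W_2\delta_\Gamma\lesssim t^{-1}H^{-3/8}(\Dc+\Mc)$, and the prefactor is $o(1)$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

\subsection{Setting the parameters}

The parameters depend only on $Q$, and are chosen in the following order.
\begin{enumerate}
\item We take $\lambda$ from Lemma \ref{lem:coer} and $A$ from Proposition \ref{prop:loops}.
\item We take $R\ge R_0$ so large that, in view of $K\lesssim\|w\|^2$, the first term in the bound of Lemma \ref{lem:far} is at most $\frac14c_0\|w\|^2$.
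\item We take $\bar t$ so small that all previous statements hold and that the terms $o(1)$ below can be absorbed.
\end{enumerate}
The numbers $e^*$ and $h^*=2H$ are those of Section \ref{sec:1D}, and the profile is $(M_\nu,M_\tau,M_3)=(M_1,M_4,M_3)$. Part (iii) of the theorem is contained in Lemma \ref{lem:1D}. The component of \eqref{eq:stripes} along $\nu^\perp$ generates no stray field, so these stripes have energy density $e^*$.

\subsection{Decomposition of the energy}

Let $T$ be any flat torus. By Lemma \ref{lem:sym}, $\E$ has a symmetric minimizer $m$ in $H^1(\Omega;\Sp^3)$ with $m_4\ge0$. Fix any such $m$, and let $\Gamma$ and $w$ be as in Section \ref{sec:rig}. Put
\[
\rho=\partial_sM_1(\bar d,z),\qquad\psi_0=\Psi(\bar d,z),\qquad v^0_\mu=V_\mu(\bar d).
\]
The $s$-derivatives of $N$, $\partial_sM_1$, $\Psi$ and $V_\mu$ vanish at $s=\pm H$, and so does $M_1$. Hence Lemma \ref{lem:ham} gives $\Lc(M^\Gamma,\rho,\psi_0,v^0)=e^*+P(\bar d)$ almost everywhere. Since $P(H)=0$ and $\int_0^HP=0$,
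\[
\int_TP(\bar d)=\int_0^HP\,\ell_\Gamma=-\int_0^HP\,\delta_\Gamma .
\]
The density $\Lc$ is quadratic in $m=M^\Gamma+w$. We integrate by parts in $z$ and use \eqref{eq:EL} for $M$. The part linear in $w$ is then $2\Rc[\partial_sN](w_n)+2\int_T\av{\Lambda_MM^\Gamma\cdot w}$. By \eqref{eq:w} we obtain the identity
\begin{equation}\label{eq:id}
\int_T\Lc(m,\rho,\psi_0,v^0)=e^*|T|-\int_0^HP\,\delta_\Gamma+\Qc(w)+2\Rc[\partial_sN](w_n).
\end{equation}

We now correct the trial fields. Let $\eta=\chi(d)^2\av{w_3}$ and
\[
\psi=\psi_0+z\eta,\qquad v_\mu=v_\mu^0+\zeta_\mu\ \text{ for }\mu\le1,\qquad v_\mu=v_\mu^0+\eta\ \text{ for }\mu>1 .
\]
The normalized trace of $\psi$ is $g(\bar d)+\eta$. Define
\[
F_0=\av{z(M_1-\partial_s\Psi)}-\frac t\pi\int_1^\infty\mu^{-2}V_\mu'\dd\mu=O(t).
\]
By \eqref{eq:flux} with $\xi=z$, we have $F_0'=\av{M_3-\partial_z\Psi}-\frac t\pi\int_0^1(g-V_\mu)\dd\mu$. We expand the squares, and use Lemma \ref{lem:dual} and \eqref{eq:id}. This gives
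\begin{equation}\label{eq:dec}
\begin{split}
\E(m)-e^*|T|\ge{}&\Big(\Qc(w)+2\Rc[\partial_sN](w_n)+\int_T\big(2\av{w_3}\eta-\eta^2\big)\Big)\\
&+\Big(-\int_0^HP\,\delta_\Gamma+\frac t\pi\int_0^1\|\zeta_\mu\|_\mu^2\dd\mu\Big)+\mathrm{Rem},
\end{split}
\end{equation}
where
\[
\mathrm{Rem}=2\Rc[F_0](\eta)+\int_T\Big(2\av{zw'}\cdot\nabla\eta-\frac{t^2}{12}|\nabla\eta|^2-\frac t\pi(\eta^2+|\nabla\eta|^2)\Big)+\frac{2t}\pi\int_0^1\!\!\int_T\eta\,\zeta_\mu\dd x\dd\mu .
\]

\subsection{Main estimate}

Let $\Zc=t\int_0^1\|\zeta_\mu-\tilde\zeta_\mu\|_\mu^2\dd\mu$. We claim that
\begin{equation}\label{eq:main}
\E(m)-e^*|T|\ge c\big(\|w\|^2+\Dc+\Mc+\Zc\big).
\end{equation}
Denote by $\Sigma$ the sum in parentheses. By \eqref{eq:w} and Lemma \ref{lem:short}, $K\lesssim\Sigma$ and $\Bc\le o(1)\Sigma$. We estimate the three terms of \eqref{eq:dec} in turn.

\emph{The first term.} We have $2\av{w_3}\eta-\eta^2\ge\chi(d)^2\av{w_3}^2$. By \eqref{eq:tz} and \eqref{eq:M}, there is $\mu\in[1/H,2/H]$ such that
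\[
H^{-5}\|\zeta_\mu\|_\mu^2\lesssim t^{-1}H^{-4}\Zc+H^{-3}\#\Sc\le o(1)\Sigma .
\]
By Proposition \ref{prop:stab}, Lemma \ref{lem:far} and the choice of $R$, the first term is at least $\frac12c_0\|w\|^2-o(1)\Sigma$.

\emph{The second term.} We use the expression for $P$ in Lemma \ref{lem:ham}. The function $\delta_\Gamma$ vanishes on $[0,r_*)$. On $[r_*,H]$, Lemma \ref{lem:decay} and $\partial_sN(H,z)=0$ give
\[
\av{|\partial_sN|^2}\lesssim s^{-7}\min\{1,(H-s)^2\}\lesssim W(s).
\]
So by \eqref{eq:beta},
\[
\int_0^H\av{|\partial_sN|^2}\delta_\Gamma\le C\Bc+o(1)K\le o(1)\Sigma .
\]
Since $P_1\ge0$, Lemma \ref{lem:par}(i) and \eqref{eq:M} give $\int_0^HP_1\delta_\Gamma\ge-C\#\Sc\ge-o(1)\Sigma$. By the minimizing property of $\zeta_\mu$, we have $\|\zeta_\mu\|_\mu^2=G_\mu+\|\zeta_\mu-\tilde\zeta_\mu\|^2_\mu$. By \eqref{eq:geom}, the second term is therefore at least $\frac1\pi(\Dc+c\Mc+\Zc)-o(1)\Sigma$.

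\emph{The remainder.} The function $\eta$ is supported in $\{|d|\le2R\}$, and $\|\eta\|_{H^1}\lesssim\|w\|$. By \eqref{eq:Rnear}, all terms of $\mathrm{Rem}$ except the last are $o(1)\|w\|^2$. By \eqref{eq:tz}, the last is at most $C\sqrt t\,\|w\|(\Mc+\Zc)^{1/2}$ in absolute value. Hence $|\mathrm{Rem}|\le o(1)\Sigma$.

Adding the three estimates proves \eqref{eq:main}. Since $\Sp^2\subset\Sp^3$, this proves part (i) of the theorem.

\subsection{The case of equality}

Suppose first that the symmetric minimizer $m$ has energy $e^*|T|$. Then $\Sigma=0$. So $m=M^\Gamma$ and $K=0$, which means that $\Gamma$ is a union of disjoint, hence parallel, closed geodesics. There are no loops, so $\tilde\zeta_\mu=0$, and $\Zc=0$ gives $\zeta_\mu=0$ for some $\mu\in[1/H,2/H]$. Thus $V_\mu(\bar d)$ solves $(1-\mu^{-2}\Delta)v=g(\bar d)$ on $T$, and in particular it is of class $C^1$.

By \eqref{eq:V3}, $V_\mu(H)\ne g(H)$. So the open set $\{|d|>H\}$ is empty. By \eqref{eq:V1} and \eqref{eq:V3}, $V_\mu'>0$ on $[r_*,H)$. A strip of width less than $2H$ would therefore produce a kink of $V_\mu(\bar d)$ along its midline. Hence $\Gamma$ is nonempty and all strips have width exactly $2H=h^*$. By the symmetries of $M$,
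\begin{equation}\label{eq:final}
m(x,z)=\big(M_1(s,z)\,\nu,\ M_3(s,z),\ M_4(s,z)\big),\qquad s=x\cdot\nu-s_0 .
\end{equation}

Finally, let $m\in H^1(\Omega;\Sp^2)$ have energy $e^*|T|$. By \eqref{eq:main} it is a minimizer in $H^1(\Omega;\Sp^3)$. So the map $m^{\rm sym}$ of Lemma \ref{lem:sym} has the form \eqref{eq:final}. Since $m_4=0$, the even part of $m'$ is $M_4(s,z)\tau$, with $\tau$ a constant unit vector. This field is divergence free and $\partial_sM_4\not\equiv0$, so $\tau=\pm\nu^\perp$. Thus $m$ has the form \eqref{eq:stripes}.

If $L=2kh^*$, the stripes with $\nu=e_1$ are $L\Z^2$-periodic, so the lower bound is attained. This proves (ii) and completes the proof of Theorem \ref{thm:main}. \qed

\end{document}
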